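# Polynomial Calculus Size Lower Bounds for the Weak Pigeonhole Principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the functional pigeonhole principle with $n$ holes requires size $\exp(n^{\Omega(1)})$ in polynomial calculus resolution (PCR), over every field and for any number of pigeons. For $m$ pigeons our bound is $\exp(\Omega(n/\log^9(2m/n)))$, and in fixed positive characteristic the power 9 improves to 4. This extends the theorem of [Mikša and Nordström '15] from $m=n+1$ to all $m>n$, and answers a question raised there and in [Razborov '15]. To our knowledge, no superpolynomial bound was previously known for $m\ge n^2$. We also give resolution refutations of size $\exp(O(\sqrt n+n/\log(2m/n)))$. Hence, for $m\le 2^{\sqrt n}$, our lower bound is optimal up to the power of the logarithm.

## 1 Introduction

Proof complexity asks how large a certificate of unsatisfiability must be in a given proof system. Many lower bounds are proved in two steps: a small proof is made simple in some local sense, and simple proofs are then ruled out. This paper concerns formulas for which the standard first step is unavailable.

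### 1.1 Size and Degree in Polynomial Calculus

Polynomial calculus [CEI96] refutes a formula by deriving $1$ from polynomials that encode its clauses. Its extension PCR [ABRW02] has separate variables for negative literals and simulates resolution. The size of a proof is its number of monomials.

Size lower bounds are usually deduced from degree lower bounds. By [IPS99], degree $D$ for a constant-width formula in $N$ variables forces size $\exp(\Omega(D^2/N))$. The degree bounds come from the reduction operators of Razborov [Razb98] and Alekhnovich and Razborov [AR03], which Mikša and Nordström [MN15] developed into a general method. This route gives nothing once $N\ge D^2$.

### 1.2 Weak Pigeonhole Principle Formulas

The formula $\mathit{FPHP}^m_n$ asserts that there is an injective function from $m$ pigeons to $n<m$ holes. Adding pigeons can only make it easier to refute. For resolution, Raz [Raz04] proved an exponential lower bound for all $m$ when functionality is not imposed. Razborov [Razb03] proved the bounds $\exp(\Omega(n/\log^2 m))$ and $\exp(\Omega(n^{1/3}))$ for $\mathit{FPHP}^m_n$ by his pseudo-width method, which was adapted to sparse graphs in [dRNRS25]. Buss and Pitassi [BP97] gave refutations of size $\exp(O(\sqrt{n\log n}))$ for large $m$.

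For PCR, Mikša and Nordström [MN15] proved that $\mathit{FPHP}^{n+1}_n$ requires size $\exp(\Omega(n))$. They asked what happens for $n^2$ or more pigeons, where the size–degree relation no longer applies; see also [Razb15]. Garlík, Gryaznov, Ren and Tzameret [GGRT26] recently obtained lower bounds over $\mathbb F_2$ for a related rank principle. They record the pigeonhole question as open.

### 1.3 Our Results

Logarithms are binary. We write $p$ for the characteristic of the field, with $p=\infty$ in characteristic zero.

**Theorem 1.1.** *Let $m>n$ and $\lambda=\log(2m/n)$. Over any field, every PCR refutation of $\mathit{FPHP}^m_n$ has size*
$$\exp\left(\Omega\left(\frac{n}{\min\{p,\lambda\}^5\,\lambda^4}\right)\right),$$
*where the implied constant is absolute. Moreover, regardless of $m$, the size is $\exp(\Omega(n^{1/10}))$ over every field and $\exp(\Omega(n^{1/5}/p))$ in characteristic $p<\infty$.*

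The case $m=n+1$ is the size bound of [MN15]. The theorem also holds without the functionality axioms, since removing axioms cannot shorten a refutation. In the other direction, we sharpen the construction of [BP97].

**Theorem 1.2.** *For all $m>n$, the formula $\mathit{FPHP}^m_n$ has resolution and PCR refutations of size $\exp(O(\sqrt n+n/\log(2m/n)))$. They do not use the functionality axioms.*

We do not try to lower the degree of a refutation. Instead we define a distance between monomials, and perform low-degree algebra in a small ball whose centre moves through the proof. There are three ingredients.

1. A tensor $g$ eliminates the monomials that constrain many pigeons too strongly. This is a dual form of the dimension count in [Razb03], and we use the random thresholds of that paper. Multipliers found by counting dimensions also appear in [Bra26, Pan26].
2. Inside a ball we use a reduction operator in the style of [AR03, MN15], with Reed–Solomon codewords in place of constant coefficients.
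3. Some holes are reserved for reading labels off monomials. Suitable weights on these holes annihilate every monomial outside one ball. We keep two independent sets of weights, so that either one can hold the ball in place while the other is chosen afresh.

The third ingredient is the main new idea. Distances between monomials were used, in a different setting, by Sokolov [Sok20].

### 1.4 Organization of This Paper

Section 2 fixes notation. Section 3 presents the method, and Section 4 proves the two theorems. Section 5 discusses the remaining gap.

## 2 Preliminaries

For $i\in[m]$ and $h\in[n]$ there are variables $x_{ih}$ and $\bar x_{ih}$. We name them so that $x_{ih}=1$ means that pigeon $i$ sits in hole $h$. The axioms are:

- the pigeon axioms $\prod_h\bar x_{ih}$;
- the hole axioms $x_{ih}x_{i'h}$ for $i\ne i'$;
- the functionality axioms $x_{ih}x_{ih'}$ for $h\ne h'$;
- the axioms $x^2-x$ and $x+\bar x-1$.

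A *PCR refutation* derives $1$ from the axioms by linear combinations and multiplications by variables. Its *size* is the total number of monomials. A refutation remains valid over extension fields, so we assume that the field $\mathbb F$ is infinite.

A *placement* is a map $f:[m]\to[n]\cup\{*\}$, where $*$ means unplaced. Its *domain* is the set of placed pigeons. It is a *matching* if no two pigeons share a hole. We view matchings as sets of pigeon–hole pairs.

We regard polynomials as functions on placements. The pigeon axiom for $i$ is then $\theta_i=[f(i)=*]$, where brackets denote indicators. All other axioms vanish on matchings.

A *box* is a tuple $t=(t_i)_{i\in[m]}$ of *rows* $t_i\subseteq[n]\cup\{*\}$. It represents the function $\prod_i[f(i)\in t_i]$. Every monomial gives a box in which each row either contains $*$ or has at most one element. The box $1$ has all rows *full*, that is, equal to $[n]\cup\{*\}$.

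We use the following form of the Chernoff–Hoeffding bounds [Hoe63].

**Fact 2.1.** *Let $X$ be a sum of independent $[0,1]$-valued variables, or the sum of a uniform sample without replacement from a list of numbers in $[0,1]$. Each of the inequalities*
$$X\le 2\,\mathbb EX+16k,\qquad X\ge \tfrac12\mathbb EX-16k$$
*fails with probability at most $e^{-5k}$. The second also holds, with $rq$ in place of $\mathbb EX$, for a sum of $r$ indicators each of which has success probability at least $q$ given the past.*

## 3 A Lower Bound Method for Proofs of High Degree

### 3.1 Frames

Fix integers $k,L\ge1$ and $w\ge 2k$, and put
$$\kappa=\min\{p,6L\},\qquad \beta=400L,\qquad D=100w,\qquad s=100D.$$
We consider structures with the following three parts.

**A graph.** There is a set $H$ of *live* holes, and each pigeon $i$ has a set $N(i)\subseteq H$ of $d$ neighbours. A matching is *live* if it uses only edges of this graph.

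**A tensor.** Each pigeon has a Reed–Solomon code $C_i\subseteq\mathbb F^{N(i)}$ of dimension $\ell_i$, where $1\le\ell_i\le d-\beta$. Thus a codeword can be interpolated uniquely from arbitrary values at any $\ell_i$ holes. There is a nonzero tensor $g\in\bigotimes_iC_i$. We view it as a function with one argument per pigeon. For a live matching $a$, substituting $a$ gives
$$g|_a\in\mathcal C_a:=\bigotimes_{i\notin\operatorname{dom}a}C_i.$$

**Blocks.** There are disjoint sets of pigeons $U_1,\dots,U_{2r}$ and disjoint sets of holes $V_1,\dots,V_{2r}\subseteq[n]\setminus H$, with $|U_j\times V_j|<2^L$. The first $r$ blocks form *half 1* and the others form *half 2*. A pigeon in no $U_j$ is *pure*.

A pigeon $i$ is *heavy* in a box $t$ if $|t_i\cap N(i)|<\ell_i+\beta$. A box is *light* if it has no heavy pigeons and all its rows contain $*$. Making the heavy rows of a monomial full produces a light box.

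We need two distances. Boxes $t,t'$ *disagree on $i$ at $a$* if exactly one of $t_i,t'_i$ contains $a(i)$. Define
$$\nu(t,t')=\max\bigl\{\#\{i: t,t'\text{ disagree on $i$ at }a\}\ :\ a\text{ a live matching with } g|_a\ne0\bigr\}.$$
This is a pseudometric with three further properties, which we use without comment.

- Changing one row changes $\nu$ by at most 1.
- Making the same rows full in both boxes does not increase $\nu$.
- If $t$ is a *hybrid* of $t^1,\dots,t^q$, meaning that each of its rows is taken from one of them, then $\nu(t,B)\le\sum_l\nu(t^l,B)$ for every box $B$.

For the second distance, let $O_j=\{\bot\}\cup(U_j\times V_j)$. The *label* $v_j(t)\in\{0,1\}^{O_j}$ has entry $1$ at $\bot$ and entry $[h\in t_i]$ at $(i,h)$. Let $\delta_\alpha(t,t')$ be the number of blocks $j$ in half $\alpha$ with $v_j(t)\ne v_j(t')$.

**Definition 3.1 (Frame).** Let $\mathcal S$ be a set of at most $e^k$ boxes of monomials. A *frame* for $\mathcal S$ is a structure as above, together with a subset of $\mathcal S$ whose members are called *fat*, satisfying the following conditions. Here $\mathcal M$ denotes the set of non-fat boxes of $\mathcal S$.

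- **(F1)** $|N(Z)|\ge(d-L)|Z|$ for every set $Z$ of at most $s$ pigeons.
- **(F2)** A box with at most two non-full rows is not fat. A box of $\mathcal S$ obtained by shrinking rows of a fat box is fat.
- **(F3)** Every $t\in\mathcal M$ has at most $w$ heavy pigeons.
- **(F4)** For every fat $t$ there is a set $X$ of at most $w$ pure pigeons such that $g|_a=0$ for each live matching $a$ with domain $X$ and $a(i)\in t_i$ for all $i\in X$.
- **(F5)** $\nu(t,t')\le\delta_\alpha(t,t')/(40\kappa)+5w/2$ for all $t,t'\in\mathcal M$ and $\alpha\in\{1,2\}$.

Our main technical result is the following.

**Theorem 3.2.** *The set of boxes occurring in a PCR refutation of $\mathit{FPHP}^m_n$ has no frame.*

For the rest of this section, suppose that $\mathcal S$ comes from a refutation and has a frame. In particular, $1\in\mathcal M$.

### 3.2 Algebra Near a Light Box

A *section* $u$ assigns an element $u(a)\in\mathcal C_a$ to each live matching $a$. A function $Q$ on placements gives the section $Qg:a\mapsto Q(a)\,g|_a$.

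Fix a light box $B$. For a live matching $M$ and $c\in\mathcal C_M$, define the section
$$\langle M,c\rangle_B(a)=[M\subseteq a]\prod_{i\notin\operatorname{dom}M}[a(i)\in B_i]\cdot c|_{a\setminus M}.$$
We read this as zero if $M$ is a set of edges that is not a matching.

Fix a basis of each $\mathcal C_M$. For a basis element $c$, call $\langle M,c\rangle_B$ a *term*, with *degree* $|M|$ and *domain* $\operatorname{dom}M$. This term equals $c$ at $M$ and vanishes unless $a\supseteq M$. By triangularity, the terms form a basis of the space of sections. Order the pairs $(M,c)$ by degree, breaking ties in a fixed way that does not depend on $B$.

Let $W_B(y)$ be the span of the terms of degree at most $y$, and let
$$I_B(y)=\sum_i\theta_i\,W_B(y-1).$$
We have $\theta_i\langle M,c\rangle_B=0$ for $i\in\operatorname{dom}M$. For other $i$,
$$\theta_i\langle M,c\rangle_B=\langle M,c\rangle_B-\sum_{h\in B_i\cap N(i)}\langle M\cup\{(i,h)\},c|_{(i,h)}\rangle_B. \tag{3.1}$$
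The same expansion gives two more facts. Multiplication by any function of one pigeon's position maps $W_B(y)$ into $W_B(y+1)$ and $I_B(y)$ into $I_B(y+1)$. If a light box $B'$ differs from $B$ in one row, then $W_B(y)\subseteq W_{B'}(y+1)$ and $I_B(y)\subseteq I_{B'}(y+1)$.

For a set $Z$ of pigeons, let $W_Z$ be the span of the terms with domain contained in $Z$. Let $I_Z=\sum_{i\in Z}\theta_iW_Z$, so that $I_Z\subseteq I_B(|Z|)$. By triangularity, an element of $W_Z$ is specified by its values on matchings with domain contained in $Z$, and these values are arbitrary. Consequently,
$$I_Z=\{u\in W_Z:\ u(a)=0\text{ whenever }\operatorname{dom}a=Z\}. \tag{3.2}$$
Indeed, any $u$ on the right satisfies $u\prod_{i\in Z}(1-\theta_i)=0$, and telescoping gives $u\in I_Z$. The other inclusion is clear.

A term of $W_Z$ is *irreducible modulo $I_Z$* if it is not the leading term of an element of $I_Z$. Each element of $W_Z$ is congruent modulo $I_Z$ to a unique combination of irreducible terms, its *reduction*.

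Call $Z$ *closed* if every $Z'\supsetneq Z$ with $|Z'|\le s$ contains a pigeon $i\notin Z$ with $|N(i)\cap N(Z'\setminus\{i\})|\le\beta$.

**Lemma 3.3.** *Every $Z$ with $|Z|\le s$ has a closed superset $\operatorname{cl}(Z)$ with $|\operatorname{cl}(Z)\setminus Z|\le|Z|/100$.*

*Proof.* Choose a maximal $Z'\supseteq Z$ of size at most $s$ in which every pigeon outside $Z$ shares more than $\beta$ holes with the rest of $Z'$. Maximality makes $Z'$ closed. By (F1), at most $2L|Z'|$ edges from $Z'$ end in a shared hole. Hence $\beta|Z'\setminus Z|\le2L|Z'|$, which gives the bound. ∎

**Lemma 3.4.** *Let $Z$ be closed, $Z\subseteq Z'$ and $|Z'|\le s$. A term of $W_Z$ that is irreducible modulo $I_Z$ is irreducible modulo $I_{Z'}$.*

*Proof.* Assume $Z'\ne Z$, and take $i\in Z'\setminus Z$ as in the definition of a closed set. Since $B$ is light, there is a set $J\subseteq B_i\cap N(i)$ of $\ell_i$ holes outside $N(Z'\setminus\{i\})$.

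Define $\rho:W_{Z'}\to W_{Z'\setminus\{i\}}$ as follows. For $\operatorname{dom}a\subseteq Z'\setminus\{i\}$, let $(\rho u)(a)$ be the unique element of $\mathcal C_a$ whose restriction to $(i,h)$ is $u(a\cup\{(i,h)\})$ for each $h\in J$.

The map $\rho$ fixes the terms whose domain omits $i$. It sends $\langle M,c\rangle_B$ with $(i,h)\in M$ to zero if $h\notin J$. If $h\in J$, it sends it to $\langle M\setminus\{(i,h)\},\varphi\otimes c\rangle_B$ for an interpolating codeword $\varphi$. By (3.2), it maps $I_{Z'}$ into $I_{Z'\setminus\{i\}}$.

Iterating, we obtain a map $W_{Z'}\to W_Z$ that fixes $W_Z$, lowers the degree of every other term, and sends $I_{Z'}$ into $I_Z$. If the leading term of a section lies in $W_Z$, this map preserves it. The lemma follows. ∎

For a term $\tau$ of degree at most $s/4$, let $R_B(\tau)$ be its reduction modulo $I_{\operatorname{cl}(\operatorname{dom}\tau)}$. Extend $R_B$ linearly. By Lemma 3.4, $R_B(\tau)$ is also the reduction modulo $I_{Z'}$ for every $Z'\supseteq\operatorname{cl}(\operatorname{dom}\tau)$ of size at most $s$.

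Apply this to the terms in (3.1), with $Z'=\operatorname{cl}(\operatorname{dom}M)\cup\operatorname{cl}(\operatorname{dom}M\cup\{i\})$. It shows that $R_B$ vanishes on $I_B(s/4)$. Also, $u-R_B(u)\in I_B(2y)$ for $u\in W_B(y)$. Therefore
$$W_B(y)\cap I_B(s/4)\subseteq I_B(2y)\qquad\text{for }y\le s/4. \tag{3.3}$$

**Definition 3.5.** A function $Q$ is *null at $B$* if $Qg\in I_B(s/4)$.

The function $1$ is not null at $B=1$. Indeed, $\operatorname{cl}(\emptyset)=\emptyset$ and $I_\emptyset=0$, so $R_B$ fixes the nonzero section $\langle\emptyset,g\rangle_B$.

**Lemma 3.6.** *For every box $t$, the section $tg$ is a combination of terms of degree at most $\nu(t,B)$ whose domains contain only pigeons with $t_i\ne B_i$.*

*Proof.* If $*\in t_i$, write $[a(i)\in t_i]$ as $[a(i)\in B_i]$ plus a signed sum of indicators $[a(i)=h]$ with $h\in t_i\triangle B_i$. If $*\notin t_i$, write it as $\sum_{h\in t_i}[a(i)=h]$. Expanding the product expresses $tg$ as a signed sum of sections $\langle M,g|_M\rangle_B$.

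Suppose $g|_M\ne0$. Let $M'$ be the part of $M$ on pigeons with $*\in t_i$. Then $g|_{M'}\ne0$, and $t,B$ disagree at $M'$ on every pigeon of $\operatorname{dom}M$. So $|M|\le\nu(t,B)$. ∎

Call $Q$ *local at $B$* if it is a linear combination of boxes within $\nu$-distance $D$ of $B$.

**Lemma 3.7.** *Let $Q$ be local at the light box $B$.*

*(a) If $Q$ is null at $B$, then so is $xQ$ for every function $x$ of one pigeon's position.*

*(b) Let $|X|\le w$. If $Qg$ vanishes at every live matching whose domain contains $X$, then $Q$ is null at $B$.*

*(c) If $B'$ is light and $\nu(B,B')\le D$, then $Q$ is null at $B$ if and only if it is null at $B'$.*

*Proof.* Lemma 3.6 gives $Qg\in W_B(D)$. For (a), equation (3.3) gives $Qg\in I_B(2D)$, so $xQg\in I_B(2D+1)$. For (b), we have $Qg=\bigl(1-\prod_{i\in X}(1-\theta_i)\bigr)Qg\in I_B(D+w)$.

For (c), pass between $B$ and $B'$ one row at a time. Every intermediate box $B''$ is light, and $Qg\in W_{B''}(2D)$. If $Q$ is null at $B''$, then $Qg\in I_{B''}(4D)$ by (3.3). Changing one row raises this bound to $4D+1\le s/4$, so $Q$ is null at the neighbouring boxes. ∎

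For a set $E$ of pigeons, let $B^E$ be $B$ with the rows in $E$ made full. Put $\Pi^B_E=\prod_{i\in E}[f(i)\in B_i]$. The next lemma says that pigeons not mentioned by $Q$ can be confined to their rows in $B$, with few exceptions.

**Lemma 3.8.** *Let $B$ be light. Let $Q$ be a combination of boxes that have full rows on $E$ and lie within distance $D$ of $B^E$.*

*(a) If $Q$ is null at $B^E$, then $\Pi^B_EQ$ is null at $B$.*

*(b) If $Q$ is not null at $B^E$, there is $Y\subseteq E$ with $|Y|\le w$ such that $\Pi^B_{E\setminus Y}Q$ is not null at $B^Y$.*

*Proof.* For any $Y\subseteq E$, multiplication by $\Pi=\Pi^B_{E\setminus Y}$ sends $\langle M,c\rangle_{B^E}$ to $\langle M,c\rangle_{B^Y}$ or to zero. The first case always applies when $\operatorname{dom}M$ avoids $E\setminus Y$. Thus $\Pi$ maps $I_{B^E}(y)$ into $I_{B^Y}(y)$. Taking $Y=\emptyset$ gives (a).

For (b), let $u=Qg$ and $u'=R_{B^E}(u)$. Then $u-u'\in I_{B^E}(2D)$, so $u'\ne0$. The leading term $\tau$ of $u'$ occurs in the reduction of some term $\tau_0$ of $u$. Hence $\tau\in W_Z$ is irreducible modulo $I_Z$, where $Z=\operatorname{cl}(\operatorname{dom}\tau_0)$.

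Set $Y=Z\cap E$. By Lemma 3.6, $\operatorname{dom}\tau_0$ avoids $E$ and has size at most $D$. So $|Y|\le D/100=w$.

The leading term of $\Pi u'$ is the term $\tau'$ at $B^Y$ with the same index $(M,c)$ as $\tau$. The boxes $B^E$ and $B^Y$ have the same rows on $Z$, so by (3.2) the term $\tau'$ is also irreducible modulo $I_Z$. Lemma 3.4, applied with $Z'=Z\cup\operatorname{cl}(\operatorname{dom}\tau')$, gives $R_{B^Y}(\tau')=\tau'$.

Reduction never produces larger terms, so $R_{B^Y}(\Pi u')\ne0$. Since $\Pi u-\Pi u'\in I_{B^Y}(2D)$, we conclude that $\Pi u\notin I_{B^Y}(s/4)$. ∎

### 3.3 Proof Strategy

We now use the blocks to discard all monomials outside one ball.

Fix a half. An *occupancy* $o$ chooses $o_j\in O_j$ for each block of that half. The placement $f^o$ is obtained from $f$ by moving $i$ to $h$ whenever $o_j=(i,h)$. Let $E(o)$ be the set of pigeons moved.

Given a light box $B$ and *weights* $\mu=(\mu_j)$ with $\mu_j\in\mathbb F^{O_j}$, define
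$$(T_{B,\mu}P)(f)=\sum_o\Bigl(\prod_j\mu_j(o_j)\Bigr)\,\Pi^B_{E(o)}(f)\,P(f^o).$$
This operator is multilinear in the $\mu_j$. We write $T_{B,o}$ when the weights are the unit vectors given by $o$. It maps a box $t$ to a combination of hybrids of $t$ and $B$, and changes only rows of pigeons in its half. Operators for different halves commute.

Let $z_\mu(t)$ be the number of blocks $j$ of the half with $\mu_j\cdot v_j(t)=0$. We say that $(B,\mu)$ *admits* $t$ if $z_\mu(t)\le\nu(t,B)$.

**Lemma 3.9.** *Suppose that $(B,\mu)$ does not admit $t$. Then $(T_{B,\mu}t')g=0$ for every box $t'$ that has the same rows as $t$ on the pigeons of this half.*

*Proof.* Let $a$ be a live matching with $g|_a\ne0$. Since $z_\mu(t)>\nu(t,B)$, some block $j$ has $\mu_j\cdot v_j(t)=0$ and contains no pigeon on which $t$ and $B$ disagree at $a$. The value $(T_{B,\mu}t')(a)$ factors over the blocks. The factor of block $j$ is
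$$(\mu_j\cdot v_j(t))\prod_{i\in U_j}[a(i)\in t_i]=0.\qquad∎$$

Call $\mu$ *separating* if, for all $t,t'\in\mathcal M$,
$$z_\mu(t)+z_\mu(t')\ge20\,(\nu(t,t')-3w).$$

**Observation 3.10.** *Let $\mu$ be separating. If $(B,\mu)$ admits $t_0,t\in\mathcal M$ and $\nu(t_0,B)\le12w$, then $\nu(t_0,t)\le5w$.*

*Proof.* We have $20(\nu(t_0,t)-3w)\le\nu(t_0,B)+\nu(t,B)\le24w+\nu(t_0,t)$. ∎

**Definition 3.11 (Test).** A *test* consists of a light box $B_{(\alpha)}$ and separating weights $\mu_{(\alpha)}$ for each half $\alpha$. We require that some *anchor* $t_0\in\mathcal M$ is admitted by both pairs and has $\nu(t_0,B_{(\alpha)})\le12w$ for both $\alpha$. Write $T_1,T_2$ for the two operators. The test *detects* $P$ if $T_1T_2P$ is not null at $B_{(1)}$.

Suppose that $P=x\sum_{t\in\mathcal M}c_tt$, where $x$ is $1$, a variable, or some $\theta_i$. Choose a half that does not contain the pigeon of $x$. By Lemma 3.9, deleting the boxes $t$ that this half does not admit leaves $(T_1T_2P)g$ unchanged. The remaining boxes lie within $5w$ of the anchor, so after this deletion $T_1T_2P$ is local at both $B_{(1)}$ and $B_{(2)}$. By Lemma 3.7(c), either box may be used to decide whether $P$ is detected.

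The functions detected by no test form a linear space. We will show that this space contains every line of the refutation once its fat monomials are deleted, but does not contain $1$. The difficulty lies in the multiplication rule.

### 3.4 Some Properties of Tests

We first show that there are enough separating weights.

**Lemma 3.12.** *Let $\Phi$ be a nonzero multilinear form in the weights $\mu_j$ of one half. Then $\Phi(\mu)\ne0$ for some separating $\mu$.*

*Proof.* Consider one block $j$ and a nonzero $u\in\mathbb F^{O_j}$. We claim that there is a distribution on vectors $\mu_j$ with $\mu_j\cdot u\ne0$ such that all labels $v$, except at most one, satisfy
$$\Pr[\mu_j\cdot v=0]\ge1/\kappa.$$
Here a label is any 0/1 vector with $v_\bot=1$.

If $u$ is not a multiple of a label, some coordinate $\gamma\ne\bot$ has $u_\gamma\notin\{0,u_\bot\}$. Choose uniformly between the linear forms $v_\gamma$ and $v_\gamma-v_\bot$. Both are nonzero on $u$, and each label is annihilated by one of them.

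Otherwise $u$ is a multiple of a label $\tilde u$. Use the form
$$v\longmapsto v_\bot-\sum_{\gamma\ne\bot}\xi_\gamma(1-2\tilde u_\gamma)(v_\gamma-\tilde u_\gamma v_\bot).$$
It equals $u_\bot\ne0$ on $u$. On a label $v$ it equals $1-\sum_{\gamma:v_\gamma\ne\tilde u_\gamma}\xi_\gamma$.

If $\kappa=p$, choose the $\xi_\gamma$ uniformly and independently from $\mathbb F_p$. If not, use isolation as in [VV86]: choose $l\in[L]$ uniformly, and independently let each $\xi_\gamma$ be $1$ with probability $2^{-l}$ and $0$ otherwise. Suppose that $v$ differs from $\tilde u$ in $q\ge1$ places. For the $l$ with $2^{l-1}\le q<2^l$, exactly one of these places is selected with probability $q2^{-l}(1-2^{-l})^{q-1}\ge1/6$. This proves the claim.

Start from any weights with $\Phi\ne0$, and replace them one block at a time. At each step apply the claim to the coefficient vector of $\Phi$ as a linear form in $\mu_j$. Then $\Phi$ stays nonzero.

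Fix $t,t'\in\mathcal M$. Each block where their labels differ annihilates at least one of the two labels with conditional probability at least $1/\kappa$. By Fact 2.1 and a union bound, with positive probability all pairs satisfy
$$z_\mu(t)+z_\mu(t')\ge\frac{\delta_\alpha(t,t')}{2\kappa}-16k.$$
By (F5) and $w\ge2k$, such weights are separating. ∎

The next lemma replaces one half of a test while the other half keeps everything local.

**Lemma 3.13.** *Let $(B,\mu)$ and $(B',\mu')$ belong to opposite halves, with $B,B'$ light, and write $T'=T_{B',\mu'}$. Suppose that $\mu'$ is separating, that $(B',\mu')$ admits $t_0\in\mathcal M$, and that*
$$\nu(t_0,B')\le12w,\qquad\nu(t_0,B)\le17w.$$
*Let $P\in\operatorname{span}\mathcal M$. Let $x$ be $1$ or a variable whose pigeon is outside the half of $T'$. Suppose that $T_{B,\mu}T'(xP)$ is not null at $B'$.*

*Then there are a light box $\hat B$, separating weights $\hat\mu$ and a box $t_1\in\mathcal M$ such that:*

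1. *$T_{\hat B,\hat\mu}T'P$ is null neither at $\hat B$ nor at $B'$;*
2. *both $(\hat B,\hat\mu)$ and $(B',\mu')$ admit $t_1$;*
3. *$\nu(t_0,\hat B)\le2w$ and $\nu(t_0,t_1)\le5w$.*

*Proof.* By Lemma 3.9, we may delete from $P$ all boxes not admitted by $(B',\mu')$. The remaining boxes $t$ satisfy $\nu(t_0,t)\le5w$.

Let $B_0$ be $t_0$ with its heavy rows made full. It is light, and $\nu(t_0,B_0)\le w$ by (F3). The box $\hat B$ will be within $2w$ of $t_0$. Thus any two of $t,B,B',B_0,\hat B$ are within $29w$ of each other. Every box below is a hybrid of at most three of these, apart from a factor $x$ or rows made full both in the box and in the centre. So all the locality hypotheses that we need hold with $D=100w$.

*Removing $x$.* By multilinearity, $T_{B,o}T'(xP)$ is not null at $B'$ for some occupancy $o$. Put $E=E(o)$ and $Q(f)=(T'P)(f^o)$. Since $T'$ commutes with multiplication by $x$,
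$$T_{B,o}T'(xP)=x'\,\Pi^B_E\,Q,$$
where $x'$ is $x$ or a constant. By Lemma 3.7(a) and (c), $\Pi^B_EQ$ is not null at $B$.

*Moving the box.* By Lemma 3.8(a), $Q$ is not null at $B^E$. By Lemma 3.7(c), it is not null at $B_0^E$. Lemma 3.8(b) now gives $Y\subseteq E$ with $|Y|\le w$ such that, for $\hat B=B_0^Y$, the function
$$\Pi^{B_0}_{E\setminus Y}Q=T_{\hat B,o}T'P$$
is not null at $\hat B$. We have $\nu(t_0,\hat B)\le2w$.

*Choosing new weights.* Take a linear functional $\Lambda$ on sections that vanishes on $I_{\hat B}(s/4)$ but not on $(T_{\hat B,o}T'P)g$. Apply Lemma 3.12 to the form
$$\Phi(\hat\mu)=\Lambda\bigl((T_{\hat B,\hat\mu}T'P)g\bigr).$$
We obtain separating $\hat\mu$ such that $T_{\hat B,\hat\mu}T'P$ is not null at $\hat B$. By Lemma 3.7(c), it is not null at $B'$ either.

In particular, its section is nonzero. By Lemma 3.9, $(\hat B,\hat\mu)$ admits some remaining box $t_1$ of $P$. ∎

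**Corollary 3.14.** *Let $P\in\operatorname{span}\mathcal M$ and let $x$ be a variable. If some test detects $xP$, then some test detects $P$.*

*Proof.* Let $t_0$ be the anchor. Apply Lemma 3.13, keeping a half that does not contain the pigeon of $x$. This gives a new pair for the other half and a box $t_1$. The new light box is within $7w$ of $t_1$, and the one we kept is within $17w$ of $t_1$.

Apply the lemma again with the halves exchanged, with $t_1$ in place of $t_0$, and with $x=1$. We obtain a box $t_2$ that is admitted by both new pairs and has $\nu(t_1,t_2)\le5w$. Its distances to the two new light boxes are at most $12w$ and $7w$. So the new pairs form a test with anchor $t_2$, and this test detects $P$. ∎

### 3.5 Completing the Argument

*Proof of Theorem 3.2.* For a line $P$ of the refutation, let $P^\circ$ be $P$ with its fat monomials deleted. We show by induction that no test detects $P^\circ$.

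*Axioms.* By (F2), an axiom has no fat monomials. If $f$ is a live matching, then moving pigeons according to occupancies of both halves gives a matching. Hence a function that vanishes on matchings is never detected.

For a pigeon axiom $\theta_i$, every occupancy that moves $i$ contributes zero. So $T_1T_2\theta_i$ vanishes whenever $i$ is placed. By the discussion after Definition 3.11, its section is zero or it is local. Lemma 3.7(b) with $X=\{i\}$ shows that it is null.

*Linear combinations.* This case is immediate.

*Multiplication.* Write $P^\circ=\sum_{t\in\mathcal M}c_tt$. Each box $xt$ with $c_t\ne0$ occurs in the refutation. (If products are implicitly multilinearized, it occurs in $P$ or in $xP$.) By (F2),
$$(xP)^\circ=xP^\circ-\sum_{t:\ xt\text{ fat}}c_t\,xt.$$
No test detects $xP^\circ$, by Corollary 3.14 and the induction hypothesis.

For a fat box $xt$ in the sum, take $X$ from (F4). The pigeons of $X$ are pure, so $T_1T_2$ leaves their rows unchanged. Thus $(T_1T_2(xt))g$ vanishes on all live matchings that place $X$. As before, this section is zero or $T_1T_2(xt)$ is local, and Lemma 3.7(b) applies. This completes the induction, so no test detects $1$.

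On the other hand, apply Lemma 3.12 in each half to $\Phi(\mu)=\prod_j\mu_j\cdot v_j(1)$, and take both light boxes to be $1$. This is a test with anchor $1$, and $T_1T_21$ is a nonzero constant. The test therefore detects $1$, a contradiction. ∎

## 4 Applications

### 4.1 The Lower Bound

We show that every sufficiently small set of monomials has a frame. Let $c>0$ be a small absolute constant, and let $A$ be a constant that is large in terms of $c$. Put
$$L=\lceil A\log(2m/n)\rceil,\qquad k=\left\lfloor\frac{cn}{\kappa^5L^4}\right\rfloor,$$
$$b=10^6\kappa,\qquad d=40bL\beta,\qquad w_0=3kd/\beta,\qquad w=50w_0,$$
$$r=\lfloor n/(8b)\rfloor,\qquad n_0=\lfloor r/b\rfloor,\qquad m_0=\lfloor m/(8r)\rfloor.$$
The parameters $\kappa,\beta,D,s$ are as in Section 3.1.

**Lemma 4.1.** *If $n<m\le e^k$, then every set $\mathcal S$ of at most $e^k$ boxes of monomials has a frame.*

*Proof.* The hypothesis gives $k\ge1$. Hence $n\ge\kappa^5L^4/c$, and $k\ge\ln n$ is large. We have $s=O(\kappa Lk)$, $d=O(\kappa L^2)$ and $n_0=\Omega(n/\kappa^2)$. Our choice of $c$, and then of $A$, therefore ensures
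$$8e\,sd^2\le Ln_0,\qquad m\le k(2^L-1),\qquad m_0b<2^L. \tag{4.1}$$

Make the following random choices.

- Choose disjoint sets of holes $H,V_1,\dots,V_{2r}$ uniformly, with $|H|=n_0$ and $|V_j|=b$.
- Independently, choose disjoint sets of pigeons $U_1,\dots,U_{2r}$ uniformly, each of size $m_0$. At least $3/4$ of the pigeons are pure.
- For each pigeon independently, choose a uniform $d$-subset $N(i)\subseteq H$ and an independent *level* $\lambda_i\in[L]$ with $\Pr[\lambda_i=l]=2^{l-1}/(2^L-1)$.

Set $\ell_i=d-(2\lambda_i-1)\beta$, which is at least $d/2$. Below we apply Fact 2.1 only $O(e^{2k})$ times, so all of its conclusions hold together with probability at least $3/4$.

**Expansion.** Expose the neighbours of a set of $y\le s$ pigeons one at a time. Each repeats an earlier hole with probability at most $2dy/n_0$. By (4.1), the probability of at least $Ly$ repetitions is at most
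$$\binom{dy}{Ly}\Bigl(\frac{2dy}{n_0}\Bigr)^{Ly}\le\Bigl(\frac y{4s}\Bigr)^{Ly}.$$
There are at most $(em/y)^y$ such sets. So (F1) fails with probability at most $\sum_{y\ge1}(em4^{-L}/s)^y<1/4$.

**Fat boxes.** Call pigeon $i$ *superheavy* in $t$ if $|t_i\cap N(i)|\le\ell_i-\beta$. Declare $t$ fat if it has at least $w_0$ pure superheavy pigeons. This gives (F2). Call $i$ *narrow* in $t$ if $t_i$ misses more than $n/(4b)$ holes. We show that a non-fat box has at most $w$ pigeons that are heavy or narrow, which includes (F3).

Let $e_i=|N(i)\setminus t_i|$. The pigeon is heavy when $e_i>2(\lambda_i-1)\beta$ and superheavy when $e_i\ge2\lambda_i\beta$. If it is heavy at level $l\ge2$, it would be superheavy at level $l-1$. Conditioned on $H$, we thus have
$$\Pr[i\text{ heavy}]\le(2^L-1)^{-1}+2\Pr[i\text{ superheavy}].$$
Every narrow row misses at least $n_0/(8b)-16k\ge n_0/(10b)$ holes of $H$, by Fact 2.1 and (4.1). For such a row, $\mathbb Ee_i\ge4L\beta$. By the Chernoff bound, the pigeon is then superheavy with probability at least $1/2$.

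Let $\eta$ be the expected number of superheavy pigeons in $t$, given $H$. The expected number of heavy or narrow pigeons is at most $4\eta+k$, so the actual number is at most $8\eta+18k$. Two further uses of Fact 2.1 show that the number of pure superheavy pigeons is at least
$$\tfrac38(\eta/2-16k)-16k.$$
If this is less than $w_0$, then $8\eta+18k\le43w_0+1000k\le w$, as required.

**Comparing live edges and labels.** Fix $t,t'\in\mathcal S$. Let $\Delta$ be the set of pairs $(i,h)\in[m]\times[n]$ such that $i$ is narrow in neither box and $h\in t_i\triangle t'_i$. Each pigeon lies in at most $n/(2b)$ of these pairs.

Obtain $\Delta'\subseteq\Delta$ by keeping exactly $n_0$ pairs at each hole that has at least $n_0$ of them, and all pairs at the other holes. Call holes of the first kind *saturated*. Put $\sigma=|\Delta'|/n\le n_0$. None of these objects depends on the random choices.

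The number of pairs of $\Delta'$ with hole in $H$, divided by $n_0$, has mean $\sigma$. By Fact 2.1 it is at most $2\sigma+16k$. This bounds the number of saturated holes in $H$. It also bounds the conditional mean of $G/d$, where $G$ is the number of graph edges in $\Delta'$. Applying Fact 2.1 to the independent neighbourhoods gives
$$G/d\le4\sigma+48k. \tag{4.2}$$

We next show that, for each half $\alpha$,
$$b\sigma\le288\,\delta_\alpha(t,t')+4608k. \tag{4.3}$$
We may assume $b\sigma\ge200k$. The half uses at most $1/8$ of the pigeons and at most $1/8$ of the holes. Apply Fact 2.1 to the pigeon degrees in $\Delta'$ divided by $n/(2b)$, and to the hole degrees divided by $n_0$. It shows that at least $|\Delta'|/3$ pairs of $\Delta'$ involve neither a pigeon nor a hole of this half.

Now expose the blocks of the half one at a time. Condition on any past in which at least $|\Delta'|/3$ pairs are still untouched. Let $F$ count the untouched pairs that fall in the next rectangle $U_j\times V_j$. An unused pigeon enters $U_j$ with probability between $1/(16r)$ and $1/(7r)$. An unused hole enters $V_j$ with probability between $b/n$ and $8b/(7n)$. Hence
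$$\frac{b\sigma}{48r}\le\mathbb EF\le1.$$
For the second moment, distinguish whether two pairs are equal, share a pigeon, share a hole, or are disjoint. This gives
$$\mathbb EF^2\le\mathbb EF\,\bigl(1+\tfrac47+\tfrac17+\mathbb EF\bigr)\le3\,\mathbb EF.$$
So $F>0$ with probability at least $b\sigma/(144r)$, and in that case $v_j(t)\ne v_j(t')$.

If fewer than $|\Delta'|/3$ pairs ever remain untouched, replace the later trials by independent coins with this success probability. We have already excluded that event. The last part of Fact 2.1 now gives (4.3).

**The tensor.** Fix an outcome for which all the estimates hold, and let $\mathcal C=\bigotimes_iC_i$. For a live matching $a$, the requirement $g|_a=0$ consists of a $\prod_{i\in\operatorname{dom}a}\ell_i^{-1}$ fraction of $\dim\mathcal C$ linear conditions. We impose two families of such requirements.

First, for each fat $t$, choose a set $X$ of $w_0$ pure superheavy pigeons and impose (F4). The fraction of conditions is at most
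$$\prod_{i\in X}(1-\beta/\ell_i)\le e^{-\beta w_0/d}=e^{-3k}.$$

Second, for each pair $t,t'$, put $y=\lceil15G/d\rceil+3k$. Require $g|_a=0$ for every live matching $a\subseteq\Delta'$ of size $y$. The fraction of conditions is at most
$$\binom Gy(2/d)^y\le(2e/15)^y\le e^{-3k}.$$

Since $(e^k+e^{2k})e^{-3k}<1$, some nonzero $g$ satisfies all the requirements.

It remains to check (F5). Let $t,t'\in\mathcal M$, and let $a$ be a live matching with $g|_a\ne0$. At most $2w$ pigeons are narrow in $t$ or $t'$. Both rows of any other pigeon contain $*$, so a disagreement on it comes from an edge of $a$ in $\Delta$. At most $2\sigma+16k$ such edges end in saturated holes. The others lie in $\Delta'$, so there are fewer than $y$ of them. By (4.2) and (4.3),
$$\nu(t,t')\le2w+62\sigma+739k\le2w+\frac{17856\,\delta_\alpha(t,t')}{b}+801k\le\frac{\delta_\alpha(t,t')}{40\kappa}+\frac{5w}2.\qquad∎$$

*Proof of Theorem 1.1.* Take a refutation of size $S$. For each pigeon whose pigeon axiom is not used, substitute $x_{ih}=0$ and $\bar x_{ih}=1$ for all $h$. This leaves a refutation of $\mathit{FPHP}^{m'}_n$ of size at most $S$, where $n<m'\le\min\{m,S\}$. The claimed bound only grows when $m$ decreases, so we may assume $m\le S$.

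If $S\le e^k$, then Lemma 4.1 contradicts Theorem 3.2. Hence $\ln S\ge\max\{k,\ln2\}$, which is the first bound. Since $m\le S$, we also have $\lambda=O(\ln S)$. Therefore $(\ln S)^{10}=\Omega(n)$, and $p^5(\ln S)^5=\Omega(n)$ when $p<\infty$. ∎

### 4.2 The Upper Bound

As in [BP97], we process the holes in groups while shrinking the set of pigeons. The saving comes from allowing a few holes to remain unresolved.

*Proof of Theorem 1.2.* We describe a strategy that queries variables and may forget answers, until the answers it remembers falsify an axiom. By the standard correspondence, an acyclic strategy with $N$ states gives a resolution refutation with $O(N)$ clauses.

There is a *basic strategy* for $q+1$ pigeons known to be confined to $q$ holes. Query the holes in turn, each time discarding the pigeon found there, if any. Some pigeon is left, and it falsifies its pigeon axiom. This takes $2^{O(q)}$ states and settles the case $m<6n$.

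For $m\ge6n$, let
$$T=\min\{\lceil\sqrt n\,\rceil,\lfloor\log(m/(3n))\rfloor\},\qquad q=\lceil n/T\rceil.$$
Use only $m_1=2^T(2q+1)\le m$ pigeons, and split the holes into $T$ groups of size at most $q$.

After round $\tau$, the strategy holds an interval $I$ of $2^{T-\tau}(2q+1)$ pigeons and a set $Y$ of holes from the first $\tau$ groups. It remembers that $I$ avoids all other holes of these groups. A hole of group $\tau'$ has weight $(3/2)^{\tau-\tau'}$ at this time. We maintain that $Y$ has weight at most $2q$.

In the next round, update the weights and add the next group to $Y$. The total weight is now at most $4q$. Split $I$ into two halves. For each hole of $Y$, the hole axioms let us find a half that avoids it, using $\mathrm{poly}(m_1)$ intermediate states. This partitions $Y$ into two sets, one left unresolved for each half. Keep the half whose set has weight at most $2q$. After $T$ rounds, $2q+1$ pigeons are confined to at most $2q$ holes, and the basic strategy finishes.

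In any round, the number of sets of weight at most $4q$ is at most
$$2^{4q}\sum_Y2^{-\operatorname{weight}(Y)}\le2^{4q}\prod_{l\ge0}\bigl(1+2^{-(3/2)^l}\bigr)^q=2^{O(q)}.$$
Each such set has $2^{O(q)}$ partial partitions. The number of states is therefore $2^{O(q)}\mathrm{poly}(m_1,n)=2^{O(q+T)}$, which is the claimed bound. PCR simulates this refutation with polynomial overhead. ∎

## 5 Concluding Remarks

The functional pigeonhole principle is exponentially hard for PCR over every field, however many pigeons there are. For $m\le2^{\sqrt n}$, the logarithm of the minimum refutation size lies between $\Omega(n/\lambda^9)$ and $O(n/\lambda)$, where $\lambda=\log(2m/n)$. For unrestricted $m$, it lies between $\Omega(n^{1/10})$ and $O(\sqrt n)$ once $m$ is large.

We have not determined the optimal exponents. The natural conjecture is that Theorem 1.2 is tight. To our knowledge this is open even for resolution, and our bounds also fall short of the resolution bound $\exp(\Omega(n/\log^2m))$ of [Razb03].

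Two steps account for our additional losses. The reduction operator requires a sparse expander of polylogarithmic degree. In large characteristic, Lemma 3.12 annihilates a label only with probability $\Omega(1/L)$. Improving either step would give better exponents.

Finally, Theorem 3.2 bounds size for formulas that lie beyond the reach of the size–degree relation. It would be interesting to find analogues of frames for other such formulas, for example the clique formulas.
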